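\documentclass[letterpaper,11pt]{amsart}
\usepackage{geometry,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\OC}{\mathcal{O}_{\mathbb{C}_p}}
\newcommand{\Dc}{\check{\mathbb{D}}}
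\newcommand{\mot}{\mathfrak{h}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Isog}{\operatorname{Isog}}

\title{Towards the Rational Torelli Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Serebrennikov proved that a birational class meets the moduli space of polarized K-trivial varieties in a finite set. We replace birational equivalence by isogeny, that is, by an isomorphism of middle motives with rational coefficients. An isogeny class has finitely many points of bounded degree over any finitely generated field, and every component of its Zariski closure is of Shimura type. The first statement extends a finiteness theorem of Faltings to all K-trivial varieties. The second is the Andr\'e--Pink--Zannier statement for isogeny classes, and we prove it for arbitrary smooth projective families. Neither the Tate nor the Mumford--Tate conjecture is assumed.
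\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A \textit{K-trivial variety} is a smooth complex projective variety with trivial canonical bundle. Let $M_{d,N}$ be the coarse moduli space of $d$-dimensional K-trivial varieties with an ample line bundle of degree $N$ \cite{Vie95}. It is defined over $\Q$. Serebrennikov \cite[Theorems B and C]{Ser26b}, building on \cite{Ser26a} and generalizing \cite{NN81,Ste85,Sze99,Huy18}, proved two statements of Torelli type. A birational class has only finitely many points in $M_{d,N}$, and a smooth projective family of K-trivial varieties with a dense set of birational fibers has all its fibers isomorphic. He later treated birational classes of good minimal models \cite{Ser26c}.

These theorems rest on the fact that a birational map preserves a lattice in cohomology. A surjective morphism of large degree, or an algebraic correspondence, respects only the rational structure. We write $\mot^w(X)$ for the Andr\'e motive \cite{And96} with Betti realization $H^w(X,\Q)$. Two K-trivial $d$-folds $X,X'$ are \textit{isogenous} if $\mot^d(X)\approx\mot^d(X')$. This holds if an algebraic cycle induces an isomorphism $H^d(X,\Q)\to H^d(X',\Q)$, and also if $X$ and $X'$ are birational (Lemma~\ref{lem:bir}). Under the Hodge conjecture it just means that the rational Hodge structures are isomorphic.

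\begin{question*}
Is a K-trivial variety with a polarization of degree $N$ determined by its isogeny class up to finitely many possibilities?
\end{question*}

Elliptic curves show that some qualification is needed. For abelian varieties, two theorems describe what happens.
\begin{enumerate}
\item An isogeny class has finitely many points in the moduli space over a given finitely generated field \cite{Fal83}.
\item The components of the Zariski closure of any subset of an isogeny class are weakly special. This is the Andr\'e--Pink--Zannier conjecture, proved by Orr for curves \cite{Orr15} and by Richard and Yafaev in general \cite{RY21}.
\end{enumerate}
The proofs of (2) use the Masser--W\"ustholz isogeny estimates or a uniform form of the Tate conjecture. Neither is available for general Calabi--Yau threefolds. We show that both statements nevertheless hold for all K-trivial varieties. In fact, the second needs no assumption on the fibers.

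A variation of Hodge structures is \textit{of Shimura type} if its period image has the same dimension as the orbit of its algebraic monodromy group (Definition~\ref{def:shimura}). By Griffiths transversality, that orbit is then a Hermitian symmetric domain.

\begin{introtheorem}\label{th:A}
Let $f:\X\to S$ be a smooth projective morphism with connected fibers between smooth complex varieties, and let $w\ge0$. Suppose that the motives $\mot^w(\X_s)$ are isomorphic to each other for all $s$ in a Zariski dense subset of $S$. Then $R^wf_*\Q$ is of Shimura type.
\end{introtheorem}

The conclusion is the best that can be expected. In a variation of Shimura type, the points with a given rational Hodge structure are dense, by real approximation. For K-trivial varieties we obtain the following strengthening of \cite[Theorem B]{Ser26b}.

\begin{introtheorem}\label{th:B}
Let $X$ be a K-trivial variety of dimension $d$, and put
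\[
\Isog_X(M_{d,N})=\{\,[(X',A')]\in M_{d,N}(\C): X'\text{ is isogenous to }X\,\}.
\]
\begin{enumerate}
\item For every finitely generated field $k\subset\C$ and every $e\ge1$, only finitely many points of $\Isog_X(M_{d,N})$ have degree at most $e$ over $k$.
\item Every irreducible component of the Zariski closure of $\Isog_X(M_{d,N})$ is of Shimura type. In particular, the isogeny class is finite outside a finite union of positive-dimensional subvarieties of Shimura type.
\end{enumerate}
\end{introtheorem}

All points of a birational class are rational over one finitely generated field. So (1) contains Serebrennikov's finiteness theorem for K-trivial varieties, and our proof does not use that theorem. Similarly, the next result contains \cite[Theorem C]{Ser26b}.

\begin{introtheorem}\label{th:C}
Let $f:\X\to S$ be a polarized smooth projective family of K-trivial $d$-folds over a smooth variety. Suppose that the fibers over a Zariski dense set $U\subseteq S(\C)$ are isogenous. Then $R^df_*\Q$ is of Shimura type. If the moduli points of these fibers have bounded degree over a finitely generated field, then all fibers of $f$ are isomorphic.
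\end{introtheorem}

In concrete families it is easy to exclude the Shimura case.

\begin{introtheorem}\label{th:D}
Let $d\ge3$, and let $X_t\subset\mathbb P^{d+1}$ be the hypersurface $\sum x_i^{d+2}=(d+2)\,t\prod x_i$, where $t\in\C$ and $t^{d+2}\ne1$. Each isogeny class contains $X_t$ for only finitely many $t$. A smooth projective variety admits a surjective morphism to $X_t$ for only finitely many $t$.
\end{introtheorem}

Let us describe the proofs and the origin of their ingredients. For points of bounded degree we follow Faltings. Kato \cite{Kat14} defined heights of motives, and Koshikawa \cite{Kos15} bounded their variation in an isogeny class by extending the arguments of \cite{Fal83,Ray85}. We prove a version of this bound which is uniform over fields of bounded degree, and compare the height with a Weil height on the base. For this we use the Hodge--Tate norms of Pila, Shankar and Tsimerman \cite{PST21}. Our Proposition~\ref{prop:comparison} is a geometric counterpart of their comparison theorems.

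Theorem~\ref{th:A} is proved by the strategy of Pila and Zannier \cite{PZ08}, and its geometric part follows \cite{Ull14,BKU24}. That strategy normally bounds an isogeny from a \emph{fixed} fiber to $\X_s$ in terms of the degree of $s$. We have no such bound. The new step is to compare $s$ only with its own Galois conjugates. If the degree of $s$ is large, then many conjugates are joined to $s$ by small isogenies (Proposition~\ref{prop:orbits}), and this does not depend on the Galois image being large. Point counting is uniform in the base point, so this suffices.

\begin{remark}
Three natural statements are not proved here. We do not remove the bound $N$, which would give finiteness of smooth minimal models. We do not treat Hodge isomorphisms that are not known to be motivated. Finally, we use the whole of $H^d$ and not only its transcendental part, so dominant rational maps are not covered.
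\end{remark}

\section{Preliminaries}

\subsection{Notation and conventions}
The letter $k$ denotes a finitely generated subfield of $\C$, with algebraic closure $\bar k\subset\C$ and Galois group $G_k$. The degree of a point $s$ is $[k(s):k]$. ``Dense'' means Zariski dense, and ``definable'' refers to $\R_{\mathrm{an},\exp}$. Constants $C$ may change from line to line. We normalize $|p|=p^{-1}$ on $\C_p$, and $\chi$ is the cyclotomic character.

\subsection{Motives and variations}
Motives are those of \cite{And96}. Morphisms are taken over $\C$ unless stated otherwise. We use the following facts \cite[Theorems 0.4, 0.5 and \S2.5]{And96}.
\begin{enumerate}
\item[(M1)] The category is abelian and semisimple. The polarization attached to an ample class is motivated.
\item[(M2)] If $M,M'$ are defined over $k$, then every morphism $M\to M'$ is defined over $\bar k$. The group $G_k$ acts on $\operatorname{Hom}(M,M')$ through a finite quotient, compatibly with \'etale realizations. By Minkowski's theorem, the order of this quotient is bounded in terms of the ranks.
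\item[(M3)] Morphisms commute with comparison isomorphisms between Weil cohomologies. This applies to the Betti--de Rham comparison at every complex embedding and to the $p$-adic de Rham comparison of \cite{Sch13}. The compatibilities needed for the latter are checked in \cite[\S3]{BS25}.
\item[(M4)] In a smooth projective family over a connected base, a flat section which is motivated at one point is motivated at all points.
\end{enumerate}

\begin{definition}
A \textit{motivated variation} of weight $w$ on a smooth variety $S$ is $\V=\epsilon R^wf_*\Q$. Here $f:\X\to S$ is smooth and projective with connected fibers, and $\epsilon$ is a flat motivated idempotent. We give $\V$ the lattice $\V_\Z$ and the polarization $Q$ induced from $R^wf_*\Q$. Its fiber at $s$, as a motive, is $M_s$. We call $\V$ \textit{immersive} if its local period maps $\Phi$ are immersions everywhere.
\end{definition}

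Let $H$ be the identity component of the Zariski closure of monodromy. It is a semisimple $\Q$-group, $\Lie H\subset\End\V_s$ is a Hodge substructure, and $\Phi$ takes values in one orbit $\Dc=H(\C)\Phi(s)$ of the flag variety \cite{Del71,And92}. No $\Q$-simple factor of $\Lie H$ is purely of type $(0,0)$. Indeed, monodromy would preserve a lattice and a definite form on it, and so would act through a finite group. For an irreducible subvariety $Y\subseteq S$, we define $H_Y$ and $\Dc_Y$ on a resolution of $Y$.

\begin{definition}\label{def:shimura}
The variation $\V$ is \textit{of Shimura type} if the generic rank of $d\Phi$ equals $\dim\Dc$. A subvariety is of Shimura type if the restriction of $\V$ to its smooth locus is. For subvarieties of $M_{d,N}$ we use the middle cohomology on an \'etale chart of the moduli stack.
\end{definition}

We need the following form of the Griffiths line bundle:
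\[
\Lambda=\bigotimes_j(\det\gr_F^j)^{\otimes(2j-w)}.
\]
Scalars act trivially on $\Lambda$. Complex conjugation exchanges the factors with opposite exponents, so the Hodge metric on $\Lambda$ is independent of the polarization. Hence \emph{every isomorphism of rational Hodge structures is an isometry on $\Lambda$}.

Suppose that $\bar S$ is a smooth projective compactification with simple normal crossing (snc) boundary and unipotent local monodromy. Then $\gr^j_F$ and $\Lambda$ have canonical extensions to $\bar S$, compatible with pullback. Near the boundary $z_1\cdots z_r=0$, the Hodge norm of a frame of $\Lambda$ and its inverse are bounded by a power of $\sum|\log|z_i||$. The metric is semipositive, and it is positive where $\Phi$ is an immersion. Thus $\Lambda$ is big if $\V$ is immersive \cite{Gri70,CKS86}, \cite[\S5]{Kol87}.

\subsection{Hodge--Tate norms}
Let $V$ be a de Rham representation of the Galois group of a $p$-adic field. We have
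\[
V\otimes\C_p=\bigoplus_jV_j,\qquad V_j=\gr^jD_{\mathrm{dR}}(V)\otimes\C_p(-j).
\]
The $j$ with $V_j\ne0$ are the \textit{weights}. A lattice $T\subset V$ defines a norm on $V\otimes\C_p$ with unit ball $T\otimes\OC$, and hence a norm on the subquotient $V_j=V_{\le j}/V_{<j}$. Giving the generators of $\Z_p(1)$ norm one, we get the \textit{Hodge--Tate norm} $\|\cdot\|_T$ on $\gr^jD_{\mathrm{dR}}(V)\otimes\C_p$ and on $\Lambda$.

Now let $V$ be a crystalline representation of the inertia group $I$ of $\Q_p$, with weights in $[0,w]$ and $w\le p-2$. We recall the theory of Fontaine and Laffaille \cite{FL82}.
\begin{enumerate}
\item[(F1)] Stable lattices $T\subset V$ correspond to strongly divisible lattices $D(T)\subset D_{\mathrm{cris}}(V)$, compatibly with duality. On finite subquotients $D$ is exact, fully faithful and preserves length. The functors $\gr^jD$ are exact.
\item[(F2)] A simple subquotient of dimension $r$ is $\F_{p^r}$, with $I$ acting by $\theta_r^{-\sum a_ip^i}$. Here $\theta_r$ is a fundamental character and $a_0,\dots,a_{r-1}\in[0,w]$ are the filtration jumps. So a subquotient $U$ killed by $p$ has $\det U=\chi^{-t(U)}$, where $t(U)=\sum_j j\dim\gr^jD(U)$.
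\item[(F3)] The norm defined by $\gr^jD(T)$ differs from $\|\cdot\|_T$ by a factor of at most $p^{w/(p-1)}$.
\end{enumerate}
To see (F3), recall that $F^jD(T)$ maps to $T\otimes F^jA_{\mathrm{cris}}$, and that $\gr^jA_{\mathrm{cris}}=(\zeta_p-1)^{-j}\OC(j)$ for $j<p$. This gives one inequality. The same argument for $T^*(-w)$ gives the other.

\begin{lemma}\label{lem:inertia}
Assume $1\le w\le(p-2)/2$, and put $b=\dim V$. Write the image of $I$ as $P\rtimes\langle\gamma\rangle$, where $P$ is the image of wild inertia and $\gamma$ has finite order prime to $p$. Then the following hold in $\End V$.
\begin{enumerate}
\item $\Z_p[\gamma^e]=\Z_p[\gamma]$ for $1\le e<(p-1)/w$.
\item $p^{3^b}\Z_p[\gamma]\subseteq\Z_p[P]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (F2), for a suitable $r$ the eigenvalues of $\gamma$ have the form $\theta^{-\sum_{i<r}a_ip^i}$, where $\theta$ generates $\mu_{p^r-1}$ and $a_i\in[0,w]$. Since $ea_i<p-1$, distinct eigenvalues have distinct $e$-th powers. These remain distinct modulo $p$, so Lagrange interpolation gives (1).

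(2) Let $N$ be a subquotient of a lattice in a crystalline representation with weights in $[-w,w]$. We claim that \emph{$I$ acts trivially on $pN^P$}. We may assume that $N$ is finite. Then $N^P$ is a sum of modules $\Z_{p^r}/p^n$, where $\Z_{p^r}=W(\F_{p^r})$ and $I$ acts by the Teichm\"uller lift of a character $\eta$ whose values generate $\F_{p^r}$. We must show that $n\ge2$ implies $\eta=1$, and we may take $n=2$.

After a Tate twist, (F1) applies. The corresponding filtered module is free of rank one over $\Z_{p^r}\otimes W(\bar\F_p)/p^2$. Since $\bar\F_p$ is algebraically closed, it is determined by its jumps $a_0,\dots,a_{r-1}\in[-w,w]$. Hence the action agrees modulo $p^2$ with the crystalline character $\prod_i\mathrm{Fr}^i(\lambda)^{-a_i}$, where $\lambda:I\twoheadrightarrow\Z_{p^r}^\times$ is the Lubin--Tate character. Evaluating where $\lambda=1+px$, we get $\sum a_ix^{p^i}=0$ for all $x\in\F_{p^r}$. So all $a_i$ vanish, and the claim follows.

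Put $R=\Z_p[P]$ and $R_i=\sum_{0\le j\le i}\gamma^jR$. By Cayley--Hamilton, $R'=R_{b-1}$ is the algebra generated by $I$. Let $I$ act on $N=R'\otimes_RR'$ by $g(x\otimes y)=gx\otimes yg^{-1}$. This is a subquotient of a lattice in a sum of copies of $V\otimes V^*$, and $1\otimes1$ is fixed by $P$. The claim gives $p\gamma^i\otimes\gamma^{-i}=p\otimes1$, and therefore
\begin{equation}\label{eq:tensor}
p\gamma^i\otimes\gamma^i=p\otimes\gamma^{2i}.
\end{equation}
Suppose that $p^cR'\subseteq R_i$ for some $i\ge1$, and let $N_i=R_i/R_{i-1}$. As a right module $N_i$ is $R/\mathfrak a$, with generator $\gamma^i$. The ideal $\mathfrak a$ is two-sided and stable under conjugation by $\gamma$. Hence $N_i\otimes_RN_i\approx R/\mathfrak a$, with generator $\gamma^i\otimes\gamma^i$. Multiplication by $p^c$ defines a bimodule map $R'\to N_i$ which kills $1$. Applying it to both factors of \eqref{eq:tensor}, we find $p^{2c+1}\in\mathfrak a$. Thus $p^{3c+1}R'\subseteq R_{i-1}$. Starting from $i=b-1$ and $c=0$, we obtain (2).
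\end{proof}

\section{Main results}

We may assume $w\ge1$ throughout, since period maps of weight zero are constant.

\subsection{Bounded degree case}
Call two families of $p$-adic norms \textit{close} if there is a constant $C$ such that, for all primes $p$, they differ by a factor of at most $p^{C/(p-1)}$. Let $E$ be a vector bundle on a projective variety over a number field. An extension of $E$ to a vector bundle on a projective integral model defines \textit{model norms} on the fibers of $E$ at $\bar\Q_p$-points, for all $p$. Any two families of model norms are close.

\begin{proposition}\label{prop:comparison}
Let $\V=\epsilon R^wf_*\Q$ be a motivated variation on $S$, defined over a number field. Let $\bar S$ be an snc compactification along which $R^wf_*\Q$ has unipotent monodromy. Then on some dense open subset of $S$, the Hodge--Tate norms defined by $\V_\Z\otimes\Z_p$ are close to the model norms of the canonical extension of $\gr^j_F$.
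\end{proposition}
\begin{proof}
\textit{Step 1: a log smooth model.} It is enough to treat all $p$ different from a fixed prime $\ell$, and then take $\ell=2,3$. Extend $f$ to a morphism of integral projective $\Z[1/\ell]$-schemes, whose target is a model of $\bar S$. We apply \cite[Theorem 3.5]{IT14} and the saturation procedure which follows it. After alterations of the source and target, we get a projective morphism $g:\Y\to\Sc'$ and an snc divisor $\Delta$ on the regular scheme $\Sc'$, containing the preimage of $\bar S\smallsetminus S$. The morphism $g$ is log smooth and saturated for the log structures given by $\Delta$ and $g^{-1}(\Delta)$. (Horizontal boundary components can be dropped before saturating. This preserves log smoothness.) We discard the image of $\Delta_\Q$ from $S$.

On $\Sc'_\Q$ the sheaves $R^qg_*\Omega^j_{\log}$ are locally free, and they are the canonical extensions of the Hodge bundles of $g$ \cite{IKN05,KMN02}. Pullback, Gysin pushforward and $\epsilon$ exhibit $\V$ as a motivated summand of $R^wg_*\Q$. The inclusion and the projection have a fixed denominator, both on the lattices and on integral models of the canonical extensions. By (M3), it suffices to treat $R^wg_*\Q$.

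The complexes $Rg_*\Omega^j_{\log}$ are perfect and commute with base change. Over $\Q$ they split locally into their cohomology bundles. Clearing denominators, we find an integer $m\ge1$ with the following property. For every $p$ and every $s\in\Sc'(\OC)$, the torsion of $H^q(\Y_s,\Omega^j_{\log})$ is killed by $m$, and the norm defined by this module differs from the model norm by a factor of at most $|m|^{-1}$.

\textit{Step 2: the local computation.} Fix $s\in(\Sc'\smallsetminus\Delta)(\bar\Q_p)$. Let $\mathfrak Y$ be the $p$-adic completion of $\Y_s$ over $\OC$, and let $Y$ be its generic fiber, of dimension $n$. Let $\nu:Y_{\mathrm{proet}}\to\mathfrak Y_{\mathrm{et}}$ be the projection. We recall Faltings' computation of $R^j\nu_*\widehat\Os^+$ \cite[\S2c]{Fal02}; see also \cite[\S\S3--4]{CK19}.

The morphism $g$ is log smooth, saturated and has no horizontal boundary. So \'etale locally $\mathfrak Y=\operatorname{Spf}R$, where $R$ is formally \'etale over
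\[
R_0=\widehat{\bigoplus}_{u\in\Z^n}\OC\,p^{\psi(u)}t^u
\]
and $\psi$ is the support function of a rational polytope. Letting $u$ run over $\Z[1/p]^n$ gives a perfectoid cover $R_\infty$ of $R$, with group $\Gamma=\Z_p(1)^n$. We have $R_\infty=R\oplus R^\perp$, where $R^\perp$ is the completed sum of the nontrivial eigenspaces of $\Gamma$. The Koszul complex shows that $H^j(\Gamma,R^\perp)$ is killed by $\zeta_p-1$. It also gives $H^j(\Gamma,R)=\Omega^j_{\log}(R)(-j)$, with the Kummer class of $t_i$ corresponding to $d\log t_i$. By almost purity, we get a map
\[
R^j\nu_*\widehat\Os^+\longrightarrow\Omega^j_{\log}(-j)
\]
whose kernel and cokernel are killed by $(\zeta_p-1)^2$. After inverting $p$, it is the canonical isomorphism of \cite[\S3]{Sch12}.

\textit{Step 3: the spectral sequence.} Consider
\[
E_2^{q,j}=H^q(\mathfrak Y,R^j\nu_*\widehat\Os^+)\Longrightarrow H^{q+j}(Y,\widehat\Os^+).
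\]
The abutment is almost isomorphic to $H^{q+j}(Y,\Z_p)\otimes\OC$ \cite[Theorem 5.1]{Sch13}. After inverting $p$ we get the Hodge--Tate spectral sequence. It degenerates, and up to sign it induces the usual identification of $V_{\le j}/V_{<j}$ with Hodge cohomology.

By Steps 1 and 2, the torsion of $E_2$ is killed by $\tau=m(\zeta_p-1)^4$. Every differential has torsion image. So the torsion of each page is a subquotient of the torsion of the previous one, and $\tau$ kills it and all the differentials. Therefore, modulo torsion, $E_\infty$ lies between $\tau^nE_2$ and $E_2$. Moreover, the saturation of each step of the filtration on the abutment exceeds that step by a module killed by $\tau^{n+1}$. It follows that the Hodge--Tate norm and the model norm differ by a factor of at most $|\tau|^{-C}$, with $C$ depending only on $n$. Since $m$ is fixed and $|\zeta_p-1|=p^{-1/(p-1)}$, the norms are close.
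\end{proof}

Let $M$ be a summand of $\mot^w(X_0)$, defined over a number field $k$, and let $V_p$ be its $p$-adic realization, of dimension $b$. For lattices $T,T'\subset V_p$ and an embedding $\iota:\bar k\to\C_p$, put $\delta_\iota=\log(\|\xi\|_T/\|\xi\|_{T'})$, where $0\ne\xi\in\Lambda$. If both lattices are stable under $G_K$ for a finite extension $K/k$, then $\delta_\iota$ depends only on $\iota|_K$. Let $\delta(T,T')$ be its mean over the embeddings of $K$. This is independent of $K$.

The next proposition is the argument of \cite{Fal83,Ray85,Kos15} in the form that we need.

\begin{proposition}\label{prop:lattices}
Fix $e\ge1$. There is a constant $C$ such that $|\delta(T,T')|\le C\log p/(p-1)$ for all $p$, all Galois extensions $K/k$ of degree at most $e$, and all $G_K$-stable lattices $T,T'\subset V_p$.
\end{proposition}
\begin{proof}
\textit{Step 1: reciprocity.} There is $u\ge1$, independent of $p$, such that the $u$-th power of any inertia element at a place not above $p$ is unipotent on $V_p$ \cite[Proposition 6.3.2]{Ber97}. Choose a prime $\ell\ne p$ above which $X_0$ has good reduction. We use the same $\ell$ for all large $p$.

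Let $U$ be a $G_K$-subquotient of $V_p$ or of $T/pT$. Suppose that $(\det U)^u=\chi^{-ut_v}$ on inertia at each $v\mid p$, and put $t=\sum_{v\mid p}[K_v:\Q_p]t_v$. The character $(\det U)^u$ is unramified outside $p$. The reciprocity law for $\ell\in K^\times$ gives
\begin{equation}\label{eq:rec}
\alpha^u=\ell^{ut}\quad\text{in }\bar\Q_p\text{, respectively in }\bar\F_p.
\end{equation}
Here $\alpha$ is a product of at most $b[K:\Q]$ eigenvalues of geometric Frobenius elements of $k$ above $\ell$. It is an algebraic integer in a finite set that depends only on $M$, $e$ and $\ell$. By the Weil conjectures, its complex absolute values are $\ell^{w[K:\Q]\dim U/2}$. If \eqref{eq:rec} holds in characteristic zero, we deduce
\begin{equation}\label{eq:balance}
\sum_{v\mid p}[K_v:\Q_p]\,(2t_v-w\dim U)=0.
\end{equation}
If $0\le t_v\le wb$, there are finitely many possible numbers $\alpha^u-\ell^{ut}$. So for large $p$ the congruence also implies \eqref{eq:balance}.

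\textit{Step 2: large $p$.} We may assume that $p>ew+2w+1$, that $k$ is unramified at $p$, and that $V_p$ is crystalline above $p$. In the notation of Lemma~\ref{lem:inertia}, the image of $G_K$ contains $P$ and $\gamma^{[K:k]}$. By part (1) of that lemma, $T$ and $T'$ are stable under all inertia groups of $k$ above $p$. So we can replace $K$ by its maximal subextension unramified above $p$.

By (F3), up to an error $C\log p/(p-1)$ we can compute $\delta$ with the lattices $\gr^jD(T)$ and $\gr^jD(T')$. We claim that the resulting number is zero. It is additive in chains of lattices and unchanged by scaling. So we may assume that $T'\subset T$ and that $U=T/T'$ is simple. By (F1), the two lattices in $\Lambda$ at $v$ differ by the factor $p^{2t_v(U)-w\dim U}$. The claim now follows from (F2) and \eqref{eq:balance}.

\textit{Step 3: fixed $p$.} The image of $G_k$ is a compact $p$-adic Lie group, so it has finitely many open subgroups of index at most $e$. Thus we can fix $K$. By additivity we can also fix $T$. Suppose that $|\delta(T,T')|\to\infty$ along a sequence of lattices $T'$. Write
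\[
T=\bigoplus\Z_px_i,\qquad T'=\bigoplus p^{a_i}\Z_px_i,\qquad a_1\le\dots\le a_b.
\]
After passing to a subsequence, each gap $a_{r+1}-a_r$ is bounded or tends to infinity. We may also assume that $\langle x_1,\dots,x_r\rangle$ converges to a subspace $U_r\subset V_p$. Call $r$ \textit{large} if its gap tends to infinity. For $g\in G_K$ and $i\le r$ we have $gx_i\in T\cap p^{-a_r}T'$. Hence $U_r$ is $G_K$-stable when $r$ is large.

Fix $\iota$. Let $\Theta$ act on $V_j$ as $2j-w$, so that $\operatorname{tr}\Theta=0$. By Sen's theorem \cite{Sen73}, $\Theta$ lies in the $\C_p$-algebra spanned by the image of $G_K$. So do the projectors onto the $V_j$. Their operator norms are therefore bounded uniformly over all stable lattices. Consequently, $T\otimes\OC$ and $T'\otimes\OC$ differ by bounded factors from lattices graded by the $V_j$.

By the elementary divisor theorem, the first graded lattice has a basis of eigenvectors $y_i$ of $\Theta$ such that suitable multiples of the $y_i$ form a basis of the second. After reordering, $\|y_i\|_{T'}=p^{a_i+O(1)}$. Summation by parts gives
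\[
\delta_\iota=\log p\sum_r(a_{r+1}-a_r)\operatorname{tr}\bigl(\Theta\mid\langle y_1,\dots,y_r\rangle\bigr)+O(1).
\]
For $i\le r<j$, the coefficient of $x_j$ in $y_i$ has absolute value at most $p^{a_r-a_{r+1}+O(1)}$. If $r$ is large, then $\langle y_1,\dots,y_r\rangle$ converges to $U_r\otimes\C_p$. The trace takes finitely many values. So it is eventually $2t_v-wr$, where $t_v$ is the weight of $\det U_r$ at the place defined by $\iota$.

By Sen's theorem again, $\chi^{t_v}\det U_r$ has finite image on inertia at $v$. After enlarging $u$, Step 1 applies to $U_r$. By \eqref{eq:balance}, the terms with $r$ large have mean zero. Thus $\delta(T,T')$ is bounded, a contradiction.
\end{proof}

\begin{theorem}\label{th:bounded}
Let $\V$ be an immersive motivated variation on $S$, defined over a finitely generated field $k$. For every motive $M$ and every $e\ge1$, the set
\[
\Sigma=\{s\in S(\bar k): [k(s):k]\le e,\ M_s\approx M\}
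\]
is finite.
\end{theorem}
\begin{proof}
Suppose not. We may pass to finite extensions of $k$, smooth locally closed subvarieties and finite \'etale covers. So we can assume that $\Sigma$ is dense, $\dim S>0$, and the local monodromy is unipotent.

\textit{Step 1: $k$ is a number field.} Shrink $S$ so that Proposition~\ref{prop:comparison} holds on it. Let $h$ be the height attached to $\Lambda$, with model norms at the finite places and Hodge norms at the infinite places. Let $h_A\ge0$ be the Weil height of an ample divisor on $\bar S$. The bundle $\Lambda$ is big and its metric has logarithmic singularities. As in \cite[\S3]{Fal83}, after shrinking $S$ we have
\begin{equation}\label{eq:northcott}
h(s)\ge C^{-1}h_A(s)-C\log(2+h_A(s)).
\end{equation}
Indeed, the mean of the archimedean Weil functions of the boundary is at most $C(1+h_A(s))$, and the logarithm is concave.

We can assume that $M=M_{s_0}$ with $s_0\in S(k)$. For $s\in\Sigma$ choose an isomorphism $\varphi:M_s\to M$. By (M2), both $s$ and $\varphi$ are defined over a Galois extension $K/k$ of bounded degree. We use $\varphi$ to identify the $K$-lines $\Lambda_s$ and $\Lambda_{s_0}$. By (M3), this is an isometry at every infinite place. Hence $h(s)-h(s_0)=\sum_p\delta'_p$, where $\delta'_p$ is the mean logarithmic ratio of the model norms above $p$. Note that $\delta'_p$ is an integer multiple of $\log p/[K:\Q]$.

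Apply Proposition~\ref{prop:comparison} at $s$ and $s_0$, and Proposition~\ref{prop:lattices} to the lattices $\V_{\Z,s_0}\otimes\Z_p$ and $\varphi(\V_{\Z,s})\otimes\Z_p$. We get $|\delta'_p|\le C\log p/(p-1)$, with $C$ independent of $s$. So $\delta'_p=0$ for $p>C[K:\Q]+1$, and $h$ is bounded on $\Sigma$. By \eqref{eq:northcott} and Northcott's theorem, $\Sigma$ is finite.

\textit{Step 2: induction on the transcendence degree.} Write $k=k_0(B)$, where $B$ is a smooth curve over $k_0$. Spread $\V$ out to a smooth family $\Sc\to B$, so that it is immersive on each fiber. After a finite \'etale cover, we have an snc compactification $\bar\Sc\to\bar B$ with unipotent monodromy. Each $s\in\Sigma$ defines an integral curve $Z_s\subset\bar\Sc_{\bar k_0}$ of degree at most $e$ over $\bar B$. Fix $s_0\in\Sigma$.

An isomorphism $M_s\to M_{s_0}$ is fixed by an open subgroup of $G_k$. So it gives an isomorphism of local systems on a common finite cover of $Z_s$ and $Z_{s_0}$, wherever both are defined. By (M4), this isomorphism is motivated at every such point. In particular it respects the Hodge filtrations, so $(\Lambda\cdot Z_s)/\deg(Z_s/\bar B)$ is independent of $s$.

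The sum of $\Lambda$ and a large multiple of a fiber is big. After discarding the $s$ in a proper closed subset, the curves $Z_s$ therefore have degree at most $C$ in a fixed projective embedding. By B\'ezout's theorem, we can assume that each has at most $C$ points outside $\Sc$.

Choose points $\beta_1,\dots,\beta_n\in B(\bar k_0)$, with $n>C^2+C$, above which $Z_{s_0}$ lies in $\Sc$. Let $F_i\subset\Sc_{\beta_i}$ consist of the points of degree at most $e$ over $k_0(\beta_i)$ whose motive occurs at a point of $Z_{s_0}$ above $\beta_i$. By induction $F_i$ is finite. Each $Z_s$ meets more than $C^2$ of the sets $F_i$. There are infinitely many curves $Z_s$, so two distinct ones share more than $C^2$ points. This contradicts B\'ezout's theorem.
\end{proof}

\subsection{General case}
Let $M$ be a summand of $\mot^w(X_0)$, defined over a finitely generated field $k$. Let $V$ be its Betti realization, of dimension $b$. Through the \'etale realizations, $G_k$ acts on the set of $\Z$-lattices in $V$.

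\begin{lemma}\label{lem:image}
The image of $G_k$ in $\prod_p\GL(V_p)$ has an open subgroup $\prod_p\G_p$ with the following property. For large $p$, the group $\G_p$ is topologically generated by pro-$p$ subgroups and by images of crystalline representations of $I$ with weights in $[0,w]$.
\end{lemma}
\begin{proof}
We may replace $k$ by finite extensions. Write $k=k_0(B)$, where $k_0$ is a number field and $M$ spreads out over the smooth variety $B$.

The connected algebraic monodromy group over $B$ is semisimple. After a finite \'etale cover of $B$, the monodromy group lifts to a finitely generated dense subgroup of the rational points of its simply connected cover. By strong approximation \cite{Nor87}, for large $p$ the $p$-adic closure of this lift is the full group of $\Z_p$-points. So the geometric monodromy in $\GL(V_p)$ is generated by pro-$p$ subgroups.

We can assume that $B$ has a $k_0$-point. Then the image of $G_k$ is generated by the geometric monodromy and the image of $G_{k_0}$ at this point. For the latter we follow Serre \cite{Serre13}. After extending $k_0$, inertia at places not above $p$ acts unipotently, for all $p$. Divide the image of $G_{k_0}$ by the closed subgroup generated by all pro-$p$ subgroups and all inertia groups above $p$. The quotient is a subquotient of $\GL_b(\F_p)$ of order prime to $p$, and it is unramified at all finite places. By Jordan's theorem it has an abelian normal subgroup of bounded index.

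By Hermite's theorem and the finiteness of class groups, one finite extension of $k_0$ kills all these quotients. Such an extension does not change the pro-$p$ subgroups or the inertia groups above $p$, for large $p$. This gives the required generation. For the same reason, passing to a further open subgroup of $\pi_1(B)$ does not change the image at large $p$. Finally, by \cite{GP13}, after a finite extension of $k$ the image of $G_k$ is the product of its $p$-adic images.
\end{proof}

\begin{proposition}\label{prop:orbits}
There is an integer $C$ with the following property. Let $q_0\ge1$, and let $T\subset V$ be a lattice whose $G_k$-orbit is sufficiently large in terms of $q_0$. Then for some integer $q\ge q_0$ there are at least $q/C$ distinct lattices $\sigma T$, $\sigma\in G_k$, with $q^CT\subseteq\sigma T$.
\end{proposition}
\begin{proof}
We may assume that $q_0$ is large. The orbit under $\prod\G_p$ is the product of the orbits of the lattices $T_p=T\otimes\Z_p$. So either $\G_p$ moves $T_p$ for some $p\ge q_0$, or the orbit of $T_p$ is large for some $p<q_0$. We use only elements of that single factor $\G_p$.

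\textit{Case 1: $p\ge q_0$, and a pro-$p$ element $g$ moves $T_p$.} Replacing $g$ by a power, we can assume that $g^p$ fixes $T_p$. Put $y=g-1$ and $z=(g^p-1)/p$. Cayley--Hamilton gives $y^b\in p\Z_p[y]$. As $p\ge b+2$, we get $z\in y+y^2\Z_p[y]$. Since $y$ is topologically nilpotent, $\Z_p[g]=\Z_p[z]$. This ring is spanned by $1,z,\dots,z^{b-1}$, so $p^{b-1}\Z_p[g]\subseteq\Z_p[g^p]$. The $p$ lattices $g^iT$ satisfy the assertion with $q=p$.

\textit{Case 2: $p\ge q_0$, and all pro-$p$ elements fix $T_p$.} By Lemma~\ref{lem:image}, some element $\gamma$ as in Lemma~\ref{lem:inertia} moves $T_p$. By part (1) of that lemma, the lattices $\gamma^iT$ with $0\le i<(p-1)/w$ are distinct. By part (2), they contain $p^{3^b}T$. Again we take $q=p$.

\textit{Case 3: $p<q_0$.} Consider the open subgroup of elements of $\G_p$ congruent to $1$ modulo $p^2$ on a fixed stable lattice. For each $n$, their $p^n$-th powers generate an open subgroup. As the orbit of $T_p$ is sufficiently large, one such element $g$ has an orbit of size $q=p^n\ge q_0$. Put $y=(g-1)/p^2$ and $z=(g^q-1)/(p^2q)$. The binomial formula gives $z\in y+p\Z_p[y]$, so $\Z_p[y]=\Z_p[z]$ by Nakayama's lemma. Hence $q^{3b}\Z_p[g]\subseteq\Z_p[g^q]$, and the $q$ lattices $g^iT$ satisfy the assertion.
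\end{proof}

Now let $\V$ be an immersive motivated variation on $S$. We use three results on definability and heights.
\begin{enumerate}
\item[(O1)] (\cite{BKT20}) The period map to the arithmetic quotient is definable. There is a finite cover of $S(\C)$ by simply connected definable open charts on which $\Phi$ is definable and the Hodge metric lies in finitely many Siegel sets. So we can divide the charts into finitely many definable \textit{pieces}, each with a flat basis of $\V_\Z$ that is Minkowski reduced for the Hodge metric at every point.
\item[(O2)] (\cite[Theorem 1.1]{Orr18}) Let $\mathfrak S\subset\GL_b(\R)$ be a Siegel set. If $g\in\mathfrak S\mathfrak S^{-1}$ has determinant $\pm1$ and $ng$ is integral, then the entries of $g$ have height at most $Cn^b$.
\item[(O3)] (\cite[Corollary 7.2]{HP16}) Let $Z_x\subset\R^m\times\R^n$ be a definable family, and let $\varepsilon>0$. There is a constant $c$, \emph{independent of $x$}, with the following property. Suppose that for some $R\ge1$ there are more than $cR^\varepsilon$ values of $y$ such that $(g,y)\in Z_x$ for a rational $g$ of height at most $R$. Then $Z_x$ contains a continuous path $(g(t),y(t))$ with $g(t)$ semialgebraic and $y(t)$ nonconstant.
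\end{enumerate}

\begin{lemma}\label{lem:AL}
Let $U\subset S(\C)$ be an irreducible analytic germ whose image under $\Phi$ has Zariski closure of dimension $\dim U$. Then the Zariski closure $Y$ of $U$ in $S$ is of Shimura type.
\end{lemma}
\begin{proof}
Let $A\subseteq\Dc_Y$ be the closure of $\Phi(U)$. The graph of $\Phi|_U$ lies in $Y\times A$, and its projection to $Y$ lies in no proper subvariety. The Ax--Schanuel theorem \cite[Theorem 1.1]{BT19}, on the smooth locus of $Y$, gives $\dim(Y\times A)\ge\dim U+\dim\Dc_Y$. Hence $\dim Y\ge\dim\Dc_Y$.
\end{proof}

\begin{proposition}\label{prop:finite}
Suppose that $S$ contains no positive-dimensional subvariety of Shimura type. Then for every motive $M$ the set $\Sigma=\{s\in S(\C):M_s\approx M\}$ is finite.
\end{proposition}
\begin{proof}
We can assume that $M=M_{s_0}$. Choose $k$ over which $\V$, its polarization, $s_0$, and all morphisms $M\otimes M\to\Q(-w)$ are defined. The set $\Sigma$ is stable under $\operatorname{Aut}(\C/k)$, and it is countable because $\V$ is immersive. Hence $\Sigma\subseteq S(\bar k)$. Suppose that $\Sigma$ is infinite. By Theorem~\ref{th:bounded}, its points have unbounded degree.

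For $s\in\Sigma$ choose an isomorphism $\varphi:M_s\to M$, and put $T=\varphi(\V_{\Z,s})$. For $\sigma\in G_k$, the conjugate $\varphi^\sigma:M_{\sigma s}\to M$ sends $\V_{\Z,\sigma s}$ to $\sigma T$. The pairing $\varphi_*Q_s$ on $M$ is fixed by $\sigma$. Therefore
\[
\psi_\sigma=(\varphi^\sigma)^{-1}\varphi:\V_s\longrightarrow\V_{\sigma s}
\]
is an isomorphism of \emph{polarized} rational Hodge structures.

If $\sigma T=T$, then $\psi_\sigma$ also preserves the lattices, so $s$ and $\sigma s$ have the same image in the arithmetic quotient. The fibers of the period map are discrete and form a definable family, so their cardinality is bounded. Thus the orbits of the lattices $T$ are unbounded as $s$ varies. Conversely, by (M2), a subgroup of bounded index in $G_{k(s)}$ fixes $\varphi$. So each point $\sigma s$ corresponds to a bounded number of lattices $\sigma T$.

By Proposition~\ref{prop:orbits}, for arbitrarily large $q$ there is $s\in\Sigma$ with at least $q/C$ distinct conjugates $\sigma s$ for which $q^C\psi_\sigma$ is integral. Enlarging $C$, we can assume that $s$ lies in a fixed piece $U$ and these conjugates lie in a fixed piece $U'$. Let $g_\sigma$ be the matrix of $\psi_\sigma$ in the reduced bases. It preserves the polarizations, which have the same discriminant, so $\det g_\sigma=\pm1$. It also carries one reduced positive form to another. By (O2), its height is at most $Cq^C$.

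Apply (O3), with $\varepsilon$ small, to the definable family
\[
Z_x=\{(g,y)\in\GL_b(\R)\times U': g\Phi(x)=\Phi(y)\},\qquad x\in U.
\]
For large $q$ and $x=s$ we obtain a path with $\Phi(y(t))=g(t)\Phi(s)$. This path in the flag variety is semialgebraic, and it is nonconstant because $\Phi$ is an immersion. A small real analytic arc of it lies in a complex algebraic curve, and the corresponding germ of that curve lies in the local image of $\Phi$. Lemma~\ref{lem:AL} now gives a positive-dimensional subvariety of Shimura type, a contradiction.
\end{proof}

The next lemma is a form of the geometric Andr\'e--Oort theorem \cite{Ull14,BKU24}. We include Ullmo's argument for completeness.

\begin{lemma}\label{lem:split}
Suppose that the monodromy group lies in $H$, and that the union of the positive-dimensional subvarieties of Shimura type is dense in $S$. Then there is a connected normal $\Q$-subgroup $L\ne1$ of $H$ such that the union of the subvarieties $Y$ of Shimura type with $H_Y=L$ is dense.
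\end{lemma}
\begin{proof}
Fix a chart in which the points of these subvarieties are dense in $S$. Consider pairs $(y,G)$, where $y$ lies in the chart and $G\subset\GL_b(\C)$ is a connected semisimple group. We require the germ of $G\Phi(y)$ at $\Phi(y)$ to have positive dimension and to lie in the image of the germ $(S,y)$. We keep the pairs for which this dimension is maximal for the given $y$. There are finitely many conjugacy classes of groups $G$, so these pairs form a definable set. Every point of the chart on a positive-dimensional subvariety of Shimura type occurs in some pair.

By Lemma~\ref{lem:AL} and maximality, the germ of $G\Phi(y)$ equals that of $\Dc_Y$, for a branch at $y$ of a subvariety $Y$ of Shimura type. By transversality, $\Lie H_Y$ has types $(-1,1)$, $(0,0)$, $(1,-1)$. The tangent space of the germ is $\mathfrak t=(\Lie H_Y)^{-1,1}\subset(\End\V_y)^{-1,1}$.

The Lie algebra $\mathfrak n$ generated by $\mathfrak t$ and $\bar{\mathfrak t}$ is the sum of the simple ideals of $\Lie H_{Y,\C}$ which are not of type $(0,0)$. It meets every $\Q$-simple factor. So $\Lie H_Y$ is the smallest rational subspace whose complexification contains $\mathfrak n$. Now $\mathfrak n$ is a definable function of $(y,G)$ with countably many values. It therefore has finitely many values, and so does $H_Y$. Let $L$ be a value of $H_Y$ taken on a dense set of points $y$.

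An integral generator $v$ of $\det\Lie L\subset\bigwedge^{\dim L}\End\V_y$ is a Hodge class at these points. The locus where some determination of $v$ is a Hodge class is closed algebraic \cite{CDK95}, so it is all of $S$. By Baire's theorem, $v$ is a Hodge class on the whole universal cover. Its monodromy translates are integral Hodge classes of the same norm, so they are finite in number. Hence $H$ normalizes $L$.
\end{proof}

\begin{theorem}\label{th:main}
Let $\V$ be a motivated variation on a smooth complex variety $S$, and let $M$ be a motive. If $\Sigma=\{s\in S(\C):M_s\approx M\}$ is dense, then $\V$ is of Shimura type.
\end{theorem}
\begin{proof}
We use induction on the generic rank $r$ of $d\Phi$. If $r=0$, the monodromy is finite and $\Dc$ is a point. Let $r>0$.

First we reduce to the immersive case. By \cite[Theorem 1.1]{BBT23}, the period map factors through a dominant algebraic map to a variety of dimension $r$. After shrinking and taking the Stein factorization, we get a smooth morphism $S\to S_1$ with $\dim S_1=r$, whose fibers are connected and have constant periods. The monodromy on each fiber is finite. So by (M4) the isomorphism class of $M_s$ is constant on it. Choose a subvariety $S_2\subset S$ which is \'etale over $S_1$ and on which $\V$ is immersive. Then $\Sigma\cap S_2$ is dense in $S_2$, and $H_{S_2}=H$. We replace $S$ by a finite \'etale cover of $S_2$ on which the monodromy lies in $H$.

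If the union of the positive-dimensional subvarieties of Shimura type is not dense, we remove its closure and contradict Proposition~\ref{prop:finite}. So Lemma~\ref{lem:split} gives a normal subgroup $L$. Write $H=L\cdot H'$ as an almost direct product. Accordingly $\Dc=\Dc_L\times\Dc'$ and $\Phi=(\Phi_L,\Phi')$.

Consider the subvariation $\W=(\V\otimes\V)^L$. Let $y$ be a smooth point of a subvariety $Y$ with $H_Y=L$. Then $\W_y$ is the space of monodromy invariants on a finite cover of the smooth locus of $Y$. By the theorem of the fixed part \cite{Del71}, it is a submotive of $M_y\otimes M_y$. The orthogonal projector onto $\W$ is flat, so $\W$ is a motivated variation by (M4). For $s\in\Sigma$, its fiber is a summand of $M\otimes M$. By (M1) there are finitely many such summands up to isomorphism, so one of them occurs on a dense set.

Up to a Tate twist, $\W=(\End\V)^L$ contains $\Lie H'$. Hence its monodromy orbit is $\Dc'$, and its period map is $\Phi'$. The map $\Phi'$ is constant along each subvariety $Y$ given by Lemma~\ref{lem:split}. These have dimension $\dim\Dc_L>0$, and their union is dense. The rank of $d\Phi'$ is maximal on a Zariski open set, so its generic value $r'$ is at most $r-\dim\Dc_L$. By induction $r'=\dim\Dc'$. Therefore $r\ge\dim\Dc_L+\dim\Dc'=\dim\Dc$, as required.
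\end{proof}

Theorem~\ref{th:A} is the case $\V=R^wf_*\Q$.

\subsection{Moduli space}

\begin{proof}[Proof of Theorem~\ref{th:B}]
The rigidified moduli stack of polarized K-trivial varieties is a Deligne--Mumford stack of finite type; see \cite[\S3.3]{Ser26b}. Choose an \'etale cover by a scheme $U$ of finite type, on which the polarization is a line bundle. Enlarging $k$, we can assume that everything is defined over $k$. The map $U\to M_{d,N}$ is surjective and quasi-finite, so points of bounded degree lift to points of bounded degree.

We claim that the middle cohomology is immersive on every smooth subvariety of $U$. The tangent space of $U$ at $(X',A')$ is $H^1(\mathcal E)$, where $\mathcal E$ is the Atiyah algebra of $A'$. There is an exact sequence
\[
H^0(T_{X'})\to H^1(\Os_{X'})\to H^1(\mathcal E)\to H^1(T_{X'}).
\]
A volume form identifies the first arrow with the hard Lefschetz isomorphism $H^{d-1,0}\to H^{d,1}$. So the last arrow is injective. Since $H^1(T_{X'})\cong\operatorname{Hom}(H^{d,0},H^{d-1,1})$, the claim follows.

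Part (1) follows from Theorem~\ref{th:bounded}, applied to a finite stratification of $U$ by smooth varieties. Part (2) follows from Theorem~\ref{th:main}, applied to the smooth loci of the components of the closure of the preimage of $\Isog_X(M_{d,N})$ in $U$.
\end{proof}

\section{Applications}

\subsection{Families}
The following lemma shows that Theorems~\ref{th:B} and~\ref{th:C} contain the birational statements of \cite{Ser26b} for K-trivial varieties.

\begin{lemma}\label{lem:bir}
Let $X$ be K-trivial. There is a finitely generated field $k$ such that every point $[(X',A')]\in M_{d,N}(\C)$ with $X'$ birational to $X$ is a $k$-rational point of $\Isog_X(M_{d,N})$.
\end{lemma}
\begin{proof}
By Kontsevich's theorem, $X$ and $X'$ have the same class in the completed Grothendieck ring of varieties \cite{DL99}. By \cite{Bit04}, the Grothendieck ring of varieties maps to that of motives. A variety of dimension $n$ maps to a class with weights at most $2n$. So $X$ and $X'$ have the same class in each weight, and (M1) gives $\mot^d(X)\approx\mot^d(X')$.

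Choose $k$ over which $X$ and divisors generating its N\'eron--Severi group are defined. A birational map $X\dashrightarrow X'$ is an isomorphism in codimension one. Hence $(X',A')$ is the Proj of the section ring of the strict transform of $A'$ on $X$. The map $\operatorname{Aut}^0(X')\to\operatorname{Pic}^0(X')$ defined by $A'$ is surjective, because its differential is the Lefschetz isomorphism used above. So we can change $A'$ by an element of $\operatorname{Pic}^0$ without changing the moduli point. We may then assume that its strict transform is defined over $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:C}]
The first assertion is a case of Theorem~\ref{th:A}. Under the additional hypothesis, the image of $U$ under the moduli map $S\to M_{d,N}$ is finite by Theorem~\ref{th:B}(1). As $U$ is dense and $S$ is irreducible, the moduli map is constant.
\end{proof}

\begin{corollary}\label{cor:dominated}
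Let $Z$ be a smooth projective variety. Consider the K-trivial $d$-folds $X'$ that admit a surjective morphism $Z\to X'$, or a fully faithful exact $\C$-linear functor $D^b(X')\to D^b(Z)$. They form finitely many isogeny classes. Hence both conclusions of Theorem~\ref{th:B} hold for the set of their points in $M_{d,N}$.
\end{corollary}
\begin{proof}
In the first case, pullback embeds $\mot^d(X')$ in $\mot^d(Z)$. In the second case the functor has a Fourier--Mukai kernel \cite{Orl97}. Its Mukai vector embeds $\mot^d(X')$ in $\bigoplus_i\mot^{d+2i}(Z)(i)$, since the adjoint functor gives a left inverse on cohomology. Now apply (M1).
\end{proof}

\subsection{The Dwork pencil}

\begin{proof}[Proof of Theorem~\ref{th:D}]
Suppose that an isogeny class contains $X_t$ for infinitely many $t$. By Theorem~\ref{th:A}, the middle cohomology of the pencil is of Shimura type, so $\dim\Dc\le1$. Each $\Q$-simple factor of $H$ acts nontrivially on $\Dc$. Hence all simple factors of $H_\C$ are of type $A_1$.

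On the other hand, the middle cohomology contains a hypergeometric local system of rank $d+1$. Its connected algebraic monodromy group is $\operatorname{Sp}_{d+1}$ for odd $d$ and $\operatorname{SO}_{d+1}$ for even $d$ \cite{BH89}. For $d\ge3$ this quotient of $H$ is almost simple of rank at least two, a contradiction. The second assertion follows from the first and Corollary~\ref{cor:dominated}.
\end{proof}

\end{document}
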